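\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\sL}{\mathsf L}
\newcommand{\sg}{\mathsf g}

\begin{document}

\title[Explosion of randomly stirred geodesics]{Explosion of randomly stirred geodesics on the diffeomorphism group of a closed Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed Riemannian manifold of dimension at least three, we construct a $C^{1,\alpha}$ velocity field whose Euler flow explodes in finite time. We prove that the explosion survives, with positive probability, the action of any smooth Lie transport noise.
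\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

Transport noise perturbs an ideal fluid by letting a prescribed random flow push its particles, while keeping Kelvin's circulation theorem intact. On the flat three dimensional torus, the vorticity $\omega=\operatorname{curl}u$ of such a fluid obeys the equation
\begin{equation}\label{EqSALT}
d\omega_t+[u_t,\omega_t]\,dt+\sum_j[\sigma_j,\omega_t]\circ dW^j_t=0,
\end{equation}
where the $\sigma_j$ are smooth divergence-free vector fields and the $W^j$ are independent Brownian motions. Without noise this is Euler's equation. Its solutions are the geodesics of the $L^2$ metric on the group $\mathscr M_0$ of volume preserving diffeomorphisms \cite{Arnold,EM}.

There are two geometric ways of making these geodesics random. Holm's equation \eqref{EqSALT} comes from the group structure of $\mathscr M_0$ \cite{Holm}; its local theory is due to Crisan, Flandoli and Holm \cite{CFH}. Angst, Bailleul and Perruchaud \cite{ABP} use the Riemannian structure instead. They obtain by Cartan development a kinetic Brownian motion on $\mathscr M_0$, which interpolates between geodesics and a Brownian-like flow. In both cases the process is only constructed up to a lifetime. This is why the homogenization theorem of \cite{ABP} is a local statement, and that work ends with the question of global existence for stronger metrics. For the $L^2$ metric, the basic question is whether a randomly perturbed geodesic can really explode.

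\smallskip

There are reasons to hope that noise removes singularities. Transport noise does so for linear advection equations \cite{FGP,FMN}, and suitable transport noises control the Navier--Stokes equations with high probability \cite{FL,Agresti}. For Euler's equation, other multiplicative noises delay or prevent explosion \cite{GHV,BMX,JR}.

On the deterministic side, singularities are now known to exist. Elgindi \cite{Elgindi} found them for axisymmetric $C^{1,\alpha}$ velocities in $\R^3$, and their stability within a symmetry class is proved in \cite{EGM}. C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} gave a multiscale construction. See \cite{SWZZ,BC} for larger H\"older exponents and higher dimensions. Singularities from smooth data were obtained recently in $\R^3$ \cite{OpenAI,Zheng} and on the torus \cite{ABC}. These results do not carry over to \eqref{EqSALT}. The solutions are axisymmetric or odd, and a general noise destroys these symmetries at once. Singular solutions also have strong linear instabilities \cite{VV,CH}. Finally, the initial velocity of \cite{ABC} is selected by solving two-point boundary value problems in time, so its stochastic analogue would depend on the future of the noise.

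\smallskip

We prove here that \emph{no smooth Lie transport noise rules out explosion}. On any closed Riemannian manifold $M$ of dimension $d\geq3$, we construct one deterministic velocity field $u_0\in C^{1,\alpha}$, smooth outside a point, with the following property (Theorem \ref{ThmNoise}). For every smooth noise and every $\lambda>0$, the solution started from $\lambda u_0$ explodes by time $1/\lambda$ with positive probability, and this probability tends to $1$ as $\lambda\to\infty$. No assumption is made on the size, the symmetries or the degeneracy of the noise.

This follows from a pathwise statement, Theorem \ref{ThmMain}. The explosion persists when the metric of $M$ is replaced by any nearby time dependent metric with the same volume form, however irregular its continuous dependence on time. For constant paths of metrics, this gives a singularity of Euler's equation on every closed manifold of dimension at least three. It is stable under perturbations of the metric, and under all small smooth volume preserving rearrangements of the initial vorticity. To our knowledge these deterministic statements are new too. For $d\geq5$ the field $u_0$ belongs to $H^s$ for some $s>\frac d2+1$, so the explosion takes place in the Hilbert manifold $\mathscr M_0$ of \cite{ABP}. We also show that Cartan development does not explode for strong right invariant metrics, as expected in \cite{ABP}. Our exponent $\alpha$ is small, and we do not decide whether the $L^2$ kinetic Brownian motion of \cite{ABP} itself explodes; see Section \ref{SubsectionCartan}.

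\smallskip

The initial vorticity is a sum of thin needles that accumulate at a point. The larger needles create a strain which shortens and widens the smaller ones, and this amplifies their vorticity. This hierarchy of separated vortices with weak self-interaction is borrowed from \cite{CMZ}, and it is a discrete relative of Elgindi's model. The mechanism requires the strain to stay aligned with infinitely many needles, whereas a hyperbolic strain amplifies misalignment. The new ingredient is a feedback device, built into the initial vorticity, which corrects the alignment at every scale. It consists of needles that create no strain when they are aligned. One family of them reduces the misalignment in some directions and increases it in others, but several families in succession reduce it in all directions. This is the principle of alternating gradient focusing in particle accelerators \cite{CLS}.

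Section \ref{SectionCascade} constructs the cascade in a model made of ordinary differential equations for matrices, and proves that it tolerates persistent errors. Section \ref{SectionGeometry} rewrites the stirred fluid as an ideal fluid in a time dependent metric. In Section \ref{SectionExplosion} we prove that the fluid follows the model, and we draw the probabilistic consequences. The local theory is given in Appendix \ref{AppendixLocal}.

\bigskip

\noindent\textbf{Notations.}
\begin{itemize}
\item The manifold $(M,g)$ is smooth, closed, connected and oriented, of dimension $d\geq3$, with volume form $\Vol$. The exterior derivative is denoted by $\dd$.
\item Points of $\R^d$ are written $\xi=(\xi',\xi_d)$. A function is \emph{axisymmetric} if it is invariant under the action of $O(d-1)$ on $\xi'$. Matrices carry the Frobenius scalar product, and two-forms are identified with antisymmetric matrices.
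\item We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ when $a\lesssim b\lesssim a$. The dependence of the constants is specified in each proof.
\end{itemize}

\section{A stable vortex cascade in Euclidean space}\label{SectionCascade}

\subsection{The strain of a vortex needle}

Set
$$
A:=\operatorname{diag}(1,\dots,1,1-d),\qquad \Ad_yS:=e^{yA}Se^{-yA},
$$
so that $|\Ad_yS|\leq e^{d|y|}|S|$. Let $Z$ be the space of symmetric traceless matrices $z$ with $z_{dd}=0$, and let $\pi$ be the orthogonal projection onto $Z$. By Mostow's decomposition theorem \cite{Mostow}, the map
$$
SO(d)\times Z\times\R\to SL_d(\R),\qquad (R,z,y)\mapsto B=Re^ze^{yA},
$$
is a diffeomorphism. We call $y$ the \textbf{stretch} of $B$ and $z$ its \textbf{tilt}. Multiplying $B$ on the right by $e^{aA}$ adds $a$ to the stretch and preserves the tilt.

A \textbf{profile} is a smooth function $\phi$ supported in the ball of radius $1/4$ centred at the last basis vector $e_d$. Push the one-form $\phi\,\dd\xi_d$ forward by $B\in SL_d(\R)$, and project the result onto divergence-free vector fields. The gradient at the origin of this vector field is
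\begin{equation}\label{EqF}
F_\phi(B)=\int\phi(\xi)\,\big((B^{-T}e_d\cdot\nabla)\nabla^2\Gamma\big)(B\xi)\,d\xi,
\end{equation}
where $\Gamma=c|x|^{2-d}$ is the fundamental solution of the Laplacian. This matrix is symmetric and traceless, and $F_\phi(RB)=RF_\phi(B)R^{-1}$ for $R\in SO(d)$. Set
$$
G_\phi(y,z):=e^{-z}F_\phi(e^ze^{yA})\,e^z .
$$
For $|z|\leq1$ and $y$ bounded above, one has $|B\xi|\asymp e^{(1-d)y}$ on the support of $\phi$, and $|B^{-T}e_d|\asymp e^{(d-1)y}$. So $G_\phi$ and its derivatives in $z$ are $O(e^{(d-1)(d+2)y})$, hence $O(e^{(d+1)y})$.

\begin{lemma}\label{LemmaJets}
Let $\chi$ be an axisymmetric profile.
\begin{enumerate}
\item[(a)] There are linear maps $\sL_0,\sL_1$ from $Z$ to matrices, independent of $\chi$, such that $G_\chi(y,0)=a(y)A$ and $\partial_zG_\chi(y,0)=a(y)\sL_0+a'(y)\sL_1$, with
$$
a(y)=\frac{e^{(d-1)y}}{1-d}\int\chi(\xi)\,(\partial_d^3\Gamma)(e^{yA}\xi)\,d\xi .
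$$
\item[(b)] Let $p\neq0$ be a homogeneous harmonic cubic polynomial on $\R^{d-1}$, and $\phi=p(\partial_{\xi'})\chi$. There are endomorphisms $\Sigma_p,\Sigma_p'$ of $Z$ and $c_p\neq0$, independent of $\chi$, such that $G_\phi(y,0)=0$ and $\partial_zG_\phi(y,0)=a'(y)\Sigma_p+a(y)\Sigma'_p$, with
$$
a(y)=c_p\,e^{(d+2)y}\int\chi(\xi)\,(\partial_d^6\Gamma)(e^{yA}\xi)\,d\xi .
$$
\item[(c)] The maps $\Sigma_p$ are symmetric. If $p_1,\dots,p_r$ is a basis of the harmonic cubics, then $\sum_j\Sigma_{p_j}^2$ is positive definite.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a profile $\phi$, set $\mu(dk):=i(2\pi)^{-d}\widehat\phi(-k)\,dk$. For any homogeneous cubic polynomial $Q$ on $\R^d$, Fourier inversion gives
\begin{equation}\label{EqFourier}
\int\phi(\xi)\,(Q(\partial)\Gamma)(B\xi)\,d\xi=\int\frac{Q(\zeta)}{|\zeta|^2}\,\mu(dk),\qquad\zeta:=B^{-T}k .
\end{equation}
Hence $F_\phi(B)=\int|\zeta|^{-2}(B^{-T}e_d\cdot\zeta)\,\zeta\otimes\zeta\,d\mu$. At $B=e^{yA}$ write $\zeta=(\varrho\theta,\zeta_d)$, with $\theta\in\mathbb S^{d-2}$, $\varrho=e^{-y}|k'|$ and $\zeta_d=e^{(d-1)y}k_d$. The ratio $q:=\varrho^2/|\zeta|^2$ satisfies
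\begin{equation}\label{Eqq}
\partial_yq=-2d\,q(1-q).
\end{equation}
Describe $z\in Z$ by the vector $z_1:=ze_d\in\R^{d-1}$ and by its upper left block $z_2$, which is traceless. Write $z_1(\theta)=z_1\cdot\theta$ and $z_2(\theta)=\theta\cdot z_2\theta$. Replacing $B$ by $e^zB$ multiplies both $\zeta$ and $B^{-T}e_d$ by $e^{-z}$. Differentiating at $z=0$, we get
\begin{equation}\label{EqDG}
\partial_zG_\phi(y,0)z=-2zF_\phi(e^{yA})+2e^{(d-1)y}\int\Big(\frac{q(1-2q)}{\varrho}z_1(\theta)+\frac{\zeta_dq^2}{\varrho^2}z_2(\theta)\Big)\zeta\otimes\zeta\,d\mu .
\end{equation}

(a) The matrix $F_\chi(e^{yA})$ is traceless and commutes with $O(d-1)$, so it equals $a(y)A$. Its last diagonal entry gives the stated formula. The trace of its upper left block gives $(d-1)a=e^{(d-1)y}\int\zeta_dq\,d\mu$. After averaging in $\theta$, the integral term in \eqref{EqDG} is a combination, with universal coefficients, of
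$$
e^{(d-1)y}\int\zeta_dq\,d\mu\qquad\text{and}\qquad e^{(d-1)y}\int\zeta_dq^2\,d\mu .
$$
By \eqref{Eqq}, both are linear combinations of $a$ and $a'$.

(b) Here $\mu=p(\theta)\mu_0$, with $\mu_0$ axisymmetric. Since $p$ is orthogonal on the sphere to all polynomials of degree at most two, $F_\phi(e^{yA})=0$. Denote spherical averages by $\langle\cdot\rangle$, and define
$$
(\Sigma_pz)_1:=\big\langle p(\theta)z_2(\theta)\,\theta\big\rangle,\qquad(\Sigma_pz)_2:=2\big\langle p(\theta)z_1(\theta)\,\theta\otimes\theta\big\rangle,
$$
$$
a:=-\frac{e^{(d-1)y}}d\int\varrho q\,d\mu_0,\qquad J:=2e^{(d-1)y}\int\varrho q(1-q)\,d\mu_0 .
$$
Use the identities $\zeta_d^2q=\varrho^2(1-q)$ and $q(1-2q)=2q(1-q)-q$. They show that the matrix \eqref{EqDG} belongs to $Z$, with components $J(\Sigma_pz)_1$ and $(J+d\,a)(\Sigma_pz)_2$. By \eqref{Eqq}, $J=a'-(d-2)a$, which gives the announced form.

By \eqref{EqFourier} with $Q=p$, the function $a$ is a nonzero multiple of
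$$
e^{(d-1)y}\int\phi\,\big(p(\partial)\Gamma\big)(e^{yA}\xi)\,d\xi=-e^{(d+2)y}\int\chi\,\big(p(\partial)^2\Gamma\big)(e^{yA}\xi)\,d\xi .
$$
As $\chi$ and $\Gamma$ are axisymmetric, we may replace $p(\partial)^2$ by its rotational average $\langle p^2\rangle\Delta_{\xi'}^3$. It remains to use that $\Delta_{\xi'}\Gamma=-\partial_d^2\Gamma$ away from the origin.

(c) The scalar product of $\Sigma_pz$ with $\tilde z\in Z$ is $2\big\langle p\,(z_1\tilde z_2+\tilde z_1z_2)\big\rangle$, which is symmetric. A homogeneous cubic orthogonal to all harmonic cubics is divisible by $|\theta|^2$. This polynomial is irreducible over $\R$, so it does not divide the product of a nonzero linear form and a nonzero traceless quadratic form. Taking $\tilde z_1=0$, and then $\tilde z_2=0$, we see that the $\Sigma_{p_j}$ have no common kernel.
\end{proof}

The function $a$ in this lemma can be prescribed almost freely. Let $a$ be a smooth function on $\R$ that vanishes on $(-\infty,-1]$. A \textbf{target} is a pair $(f,\sL)$ of one of the two forms
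$$
(a,\ a\sL_0+a'\sL_1)\ \text{ with }0\leq a\leq1,\qquad\text{or}\qquad(0,\ a'\Sigma_p+a\Sigma_p').
$$
Targets of the first kind are called \emph{accelerating}, and those of the second kind \emph{focusing}.

\begin{proposition}\label{PropProfiles}
Let a target $(f,\sL)$ and $y_*,\kappa>0$ be given. There is a profile $\phi$ such that, for $y\leq y_*$ and $|z|\leq1$,
$$
G_\phi(y,z)=\tilde f(y)A+\tilde\sL(y)z+O\big(|z|^2e^{(d+1)y}\big),\qquad|\tilde f-f|+|\tilde\sL-\sL|\leq\kappa\,e^{(d+1)y}.
$$
The constant in the remainder depends on $\phi$.
\end{proposition}

\begin{proof}
By Lemma \ref{LemmaJets}, it suffices to approximate the given function $a$ by the functions appearing there, in the norm $\sup_{y\leq y_*}e^{-(d+1)y}(|a|+|a'|)$. By homogeneity of $\Gamma$, these functions are nonzero multiples of
$$
e^{\beta y}\int\chi(\xi)\,(\partial_d^l\Gamma)(e^{dy}\xi',\xi_d)\,d\xi,
$$
with $l=3$ or $l=6$, and an exponent $\beta\geq d+1$ that depends only on $l$ and $d$. For the distribution $\chi=\Delta_{\xi'}^j\delta_{e_d}$ this expression equals $(-1)^j\partial_d^{l+2j}\Gamma(e_d)\,e^{(\beta+2dj)y}$, and the coefficient is nonzero. Radial mollifications of $\chi$ are axisymmetric profiles, and they approximate this exponential in the required norm. Finally $e^{-\beta y}a(y)$ is a smooth function of $e^{2dy}\in[0,e^{2dy_*}]$. It is therefore a $C^1$ limit of polynomials in that variable.
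\end{proof}

Note that $G_\phi(y,0)$ is \emph{exactly} a multiple of $A$. This will allow us to choose the profiles first and the size of the tilt afterwards.

\subsection{Focusing and acceleration}

A \textbf{programme} is a finite list of targets. We write it as $(f_\rho,\sL_\rho)_{0\leq\rho<\bar\rho}$, each target occupying a unit interval of the scale parameter $\rho$. A programme transforms an \emph{input} $(y_0,z_0)\in C^1([0,T],\R\times Z)$ through the system
\begin{equation}\label{EqIdeal}
\begin{split}
\partial_\rho\bar y(\rho,\tau)&=\int_0^\tau f_\rho\big(\bar y(\rho,s)\big)\,ds,\\
\partial_\rho\bar z(\rho,\tau)&=\int_0^\tau\pi\Ad_{\bar y(\rho,\tau)-\bar y(\rho,s)}\Big(\sL_\rho\big(\bar y(\rho,s)\big)\bar z(\rho,s)\Big)\,ds,
\end{split}
\end{equation}
started from the input at $\rho=0$. The \emph{output} is the solution at $\rho=\bar\rho$. We show in Section \ref{SubsectionRenorm} that \eqref{EqIdeal} describes the deformation felt inside a nested family of weak needles. Dots denote derivatives in the time $\tau$. We consider inputs such that
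\begin{equation}\label{EqWindow}
|\dot y_0-1|\leq\nu\quad\text{and}\quad|z_0|+|\dot z_0|\leq\delta,\qquad\text{at all times where }y_0\geq0 .
\end{equation}

\begin{proposition}\label{PropDesign}
There exist $\nu\in(0,1/20]$, an integer $K\geq20$, a constant $C_1\geq2$ and a programme with the following properties. Let $\delta>0$, and let the input satisfy \eqref{EqWindow}, with $y_0$ increasing, $y_0(0)\leq0$ and $y_0\leq10$. Then the output $(\bar y,\bar z)$ satisfies:
\begin{enumerate}
\item[(i)] $(\bar y,\bar z)=(y_0,z_0)$ where $y_0\leq1$;
\item[(ii)] $\dot y_0\leq\dot{\bar y}\leq\dot y_0+K-1$, with equality on the right where $y_0\geq3$;
\item[(iii)] $\bar y<2K-1$ where $y_0\leq3$, and $\bar y\geq5K$ if $y_0=10$;
\item[(iv)] $|\bar z|+|\dot{\bar z}|\leq C_1\delta/2$ where $y_0\geq0$, and $|\bar z|+|\dot{\bar z}|/K\leq\delta/2$ where $y_0\geq2$.
\end{enumerate}
\end{proposition}

\begin{proof}
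\emph{Step 1: one focusing block.} Choose $\beta_1,\dots,\beta_r\in C_c^\infty(0,1)$ with disjoint supports and $\int(\beta_j')^2=1$. For $0\leq\rho<2r$, let $(b_\rho,p_\rho)$ run through the list
$$
(-\beta_1',p_1),\ (\beta_1,p_1),\ \dots,\ (-\beta_r',p_r),\ (\beta_r,p_r).
$$
Consider on $0\leq s\leq1$ the equation
\begin{equation}\label{EqBlock}
\partial_\rho z(\rho,s)=\vartheta\int_0^sb_\rho'(s')\,\Sigma_{p_\rho}z(\rho,s')\,ds',\qquad z(0,\cdot)\equiv z_{\rm in},
\end{equation}
and expand $z(2r,1)$ in powers of $\vartheta$. The first order term vanishes because $\int b_\rho'=0$. The second order term is
$$
\vartheta^2\iint_{\rho'<\rho}\Big(\int_0^1b'_\rho\,b_{\rho'}\Big)\Sigma_{p_\rho}\Sigma_{p_{\rho'}}z_{\rm in}\,d\rho'd\rho=-\vartheta^2\sum_j\Sigma_{p_j}^2z_{\rm in}.
$$
By Lemma \ref{LemmaJets}(c), we can fix $\vartheta>0$ and $c\in(0,1/2)$ such that $|z(2r,1)|\leq(1-2c)|z_{\rm in}|$.

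\smallskip

\emph{Step 2: many short blocks.} Let $1/h$ be a large integer. For $0\leq m<9/h$, set $x_m:=1+mh$. Block number $m$ consists of the $2r$ focusing targets with polynomials $p_\rho$ and functions $a(y)=\vartheta b_\rho((y-x_m)/h)$. The programme starts with these blocks, in increasing order of $m$. Constants in this step do not depend on $h$ or $\nu$.

During these blocks $\bar y=y_0$, and we use $y=y_0$ as time variable. Let $z^m(y)$ be the tilt after $m$ blocks, and set
$$
X_m:=|z^m(x_m)|,\qquad V_m:=\sup_{y\geq x_m}|\partial_yz^m| .
$$
The system is causal, so values of $y$ that are not attained can be ignored.

Block $m$ does nothing for $y\leq x_m$. On $[x_m,x_{m+1}]$, in the variable $s=(y-x_m)/h$, its equation differs from \eqref{EqBlock} by an operator of norm $O(\nu+h)$ on continuous functions. Its input differs from a constant by at most $hV_m$. For $y\geq x_{m+1}$ the integral in \eqref{EqIdeal} runs over $[x_m,x_{m+1}]$ only. It depends on $y$ only through $\Ad$, and $\int|\sL_\rho|\,dy\lesssim1$. Fix $\nu$ small enough. We then have, for all small $h$,
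$$
X_{m+1}\leq(1-c)X_m+ChV_m,\qquad V_{m+1}\leq V_m+C(X_m+hV_m),
$$
and
$$
|z^{m+1}|+h|\partial_yz^{m+1}|\lesssim X_m+hV_m\qquad\text{on }[x_m,x_{m+1}].
$$
The quantity $V_m+(C/c)X_m$ grows at most by a factor $1+O(h)$ at each of the $9/h$ steps. So $V_m\lesssim\delta$, and then $X_m\lesssim((1-c)^m+h)\delta$. Later blocks do not modify the tilt on $[x_m,x_{m+1}]$, and $(1-c)^{1/h}\leq h$ for small $h$. At the end of the blocks the tilt therefore satisfies
\begin{equation}\label{EqFocused}
|z|\leq C_0h\delta,\qquad|\dot z|\leq C_0\delta,\qquad\text{where }y_0\geq2,
\end{equation}
with $C_0$ independent of $h$.

\smallskip

\emph{Step 3: acceleration.} Fix an integer $K\geq\max(20,4C_0)$. Complete the programme with $K-1$ copies of an accelerating target with $f=0$ on $(-\infty,2]$ and $f=1$ on $[3,\infty)$. These targets have no effect where $y_0\leq2$. We have $\bar y\geq y_0$ and $\partial_\rho\dot{\bar y}=f(\bar y)$, which gives (i) and (ii). The input needs a time at most $1.1$ to go from $2$ to $3$, and at least $6$ to go from $3$ to $10$. This gives (iii).

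The times where $y_0\geq2$ form an interval of length at most $9$, on which $\bar y$ and $\dot{\bar y}$ are bounded in terms of $K$. The right hand side of the equation for $\bar z$ and its time derivative involve $\bar z$, but not $\dot{\bar z}$. Gr\"onwall's lemma in $\rho$ and \eqref{EqFocused} give on that interval
$$
|\bar z|\leq C_Kh\delta,\qquad|\dot{\bar z}|\leq C_0\delta+C_Kh\delta,
$$
with $C_K$ independent of $h$. Fix $h$ such that $2C_Kh\leq1/4$. This proves the second part of (iv). The first part then holds for a large enough $C_1$.
\end{proof}

From now on we fix $\nu,K,C_1$ and this \emph{main programme}, and we set $Y:=3K$. We also fix a \emph{starting programme}, made of one accelerating target with $f=1$ on $[0,\infty)$. It turns the input $(0,0)$ into the output $(\tau,0)$.

\subsection{Renormalization of a chain of needles}\label{SubsectionRenorm}

Take one of the two programmes. Choose for each of its targets a profile as in Proposition \ref{PropProfiles}, with parameters $y_*$ and $\kappa\leq1$. Let $1/\eps$ be an integer, and let $\phi_i$ be the profile attached to $\rho=i\eps$. An \textbf{$(\eps,\eta)$-chain} is a family of $C^1$ paths $B_i:[0,T]\to SL_d(\R)$, for $0\leq i\leq\bar\rho/\eps$, with a common initial value, such that
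\begin{equation}\label{EqChain}
\dot B_{i+1}B_{i+1}^{-1}=\dot B_iB_i^{-1}+\eps\big(F_{\phi_i}(B_i)+E_i\big),\qquad|E_i|\leq\eta\,e^{(d+1)y_i}.
\end{equation}
Here $(y_i,z_i)$ are the stretch and the tilt of $B_i$. We call the first of these pairs the input and the last one the output. We assume nothing about the errors $E_i$ beyond this bound. For a function $a$ of time, set
$$
\|a\|_*:=\sup_{[0,T]}e^{-y_0}\big(|a|+|\dot a|\big).
$$

\begin{lemma}\label{LemmaComparison}
There are constants $y_*$ and $C$, depending only on the two programmes and on $C_1$, with the following property. Given $\iota\in(0,1)$, choose $\kappa$ small enough, then $\delta$, and then $\eps$ and $\eta$. Consider an $(\eps,\eta)$-chain whose input satisfies
\begin{equation}\label{EqInput}
0\leq\dot y_0\leq2,\qquad y_0\leq10,\qquad\int_0^Te^{y_0}\leq3e^{10},\qquad|z_0|+|\dot z_0|\leq2C_1\delta,
\end{equation}
and let $(\bar y,\bar z)$ solve \eqref{EqIdeal} with the same input. Then, for all $i$,
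$$
\|y_i-\bar y(i\eps,\cdot)\|_*+\delta^{-1}\|z_i-\bar z(i\eps,\cdot)\|_*\leq\iota,
$$
and
\begin{equation}\label{EqCrude}
|y_i-y_0|\leq C,\qquad y_i\leq y_*-1,\qquad|z_i|\leq1/2 .
\end{equation}
All the choices are independent of $T$ and of the input.
\end{lemma}

\begin{proof}
We view \eqref{EqIdeal} as an ordinary differential equation for $(y-y_0,(z-z_0)/\delta)$, in the Banach space with norm $\|\cdot\|_*$. On a ball of that space, $y-y_0$ is bounded. The integrands therefore vanish unless $y_0$ exceeds a fixed constant. By \eqref{EqInput}, this happens only on a final time interval of bounded length, where the weight $e^{-y_0}$ is comparable to $1$. So the vector field is bounded and Lipschitz on balls, uniformly in the input.

The solution equals the input where $y_0\leq-1$. Since $0\leq f_\rho\leq1$ and the second equation is linear in $\bar z$, the solution exists up to $\bar\rho$ and stays in a fixed ball. Let $\mathcal O$ be this ball with its radius increased by one. We choose $C$ and $y_*$ so that \eqref{EqCrude} holds on $\mathcal O$ when $\delta$ is small.

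Suppose that $(y,z):=(y_i,z_i)$ lies in $\mathcal O$. Write $B_i=Re^ze^{yA}$ and $B_{i+1}=Re^z(I+S)e^{yA}$. Equation \eqref{EqChain} becomes
$$
\dot S=\dot y\,[A,S]+\eps\,G\,(I+S),\qquad S(0)=0,\qquad G=G_{\phi_i}(y,z)+O\big(\eta e^{(d+1)y}\big).
$$
Thus $S=\eps\,\mathcal I\big(G(I+S)\big)$, where $\mathcal Ia(\tau):=\int_0^\tau\Ad_{y(\tau)-y(s)}a(s)\,ds$. If $|a|\leq e^{(d+1)y_0}$, then
$$
|\mathcal Ia(\tau)|\lesssim\int_0^\tau e^{d(y_0(\tau)-y_0(s))}e^{(d+1)y_0(s)}\,ds\lesssim e^{dy_0(\tau)} .
$$
The derivative of $\mathcal Ia$ is $\dot y[A,\mathcal Ia]+a$, so $\|\mathcal Ia\|_*\lesssim1$, with a constant independent of the profiles.

Let $O_*$ denote bounds in $\|\cdot\|_*$ whose constants may depend on the profiles. For small $\eps$ we get $S=\eps\mathcal IG+O_*(\eps^2)$. Set $\mathsf a(\tau):=\int_0^\tau\tilde f(y)\,ds$, and write $I+S=(I+S')e^{\eps\mathsf aA}$. Proposition \ref{PropProfiles} gives
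$$
S'=\eps\,\mathcal I(\tilde\sL z)+\eps\,O_*(\delta^2+\eta+\eps).
$$
By Taylor's formula, the stretch of $e^z(I+S')$ has the form $\chi_1(z,S')S'$, and its tilt has the form $z+\pi S'+\chi_2(z,S')S'$. Here $\chi_1,\chi_2$ are smooth and $\chi_2(0,0)=0$. Consequently
\begin{align*}
\Big\|y_{i+1}-y_i-\eps\int_0^\cdot f_{i\eps}(y_i)\,ds\Big\|_*&\leq\eps\big(C\kappa+C_\kappa(\delta+\eta+\eps)\big),\\
\big\|z_{i+1}-z_i-\eps\,\pi\mathcal I\big(\sL_{i\eps}(y_i)z_i\big)\big\|_*&\leq\eps\big(C\kappa\delta+C_\kappa(\delta^2+\eta+\eps)\big),
\end{align*}
where only $C_\kappa$ depends on the profiles. Divide the second line by $\delta$. The chain is then the explicit Euler scheme for \eqref{EqIdeal}, with an error per step at most $\eps$ times
$$
C\kappa+C_\kappa\big(\delta+(\eta+\eps)/\delta\big).
$$
This quantity is arbitrarily small if the parameters are chosen in the stated order. The discrete Gr\"onwall lemma shows, by induction on $i$, that the chain stays within distance $\iota$ of the solution, and in particular in $\mathcal O$.
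\end{proof}

\begin{definition}
A $C^1$ path $(y_0,z_0)$ on $[0,T]$ is \textbf{admissible} if $y_0(0)\leq0$, $y_0\leq10$, condition \eqref{EqWindow} holds, and
\begin{equation}\label{EqPast}
\tfrac12e^{y_0/2}\leq\dot y_0\leq2\quad\text{and}\quad|z_0|+|\dot z_0|\leq C_1\delta\,(2-e^{y_0}),\qquad\text{where }y_0\leq0 .
\end{equation}
\end{definition}

Admissible paths satisfy \eqref{EqInput}. The next statement says that the main programme reproduces admissibility at a speed $K$ times larger.

\begin{proposition}\label{PropRenorm}
One can fix the profiles, $\delta$, and $\eps_0,\eta_0>0$ so that the following holds for every $(\eps,\eta_0)$-chain with $\eps\leq\eps_0$. Denote its output by $(y,z)$.
\begin{enumerate}
\item[(a)] For the main programme and an admissible input, \eqref{EqCrude} holds. Set
$$
y^+(\tau):=y(\tau/K)-Y,\qquad z^+(\tau):=z(\tau/K),\qquad0\leq\tau\leq KT .
$$
If $y^+\leq10$, then $(y^+,z^+)$ is admissible and $y_0<10$.
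\item[(b)] For the starting programme, with $B_0\equiv I$ and $T\leq12$, \eqref{EqCrude} holds. If $y\leq10$, then $(y,z)$ is admissible and $T<11$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{LemmaComparison} with $\iota=\nu e^{-10}$. Part (b) follows by comparison with $(\tau,0)$. For (a) we use Proposition \ref{PropDesign}. If $y_0=10$ at some time, then $y\geq5K-1>Y+10$ at that time, which is excluded. Also $y^+(0)\leq-Y$. We check the remaining conditions in two cases.

Where $y\geq2K$, property (iii) gives $y_0\geq3$. By (ii) and (iv),
$$
|\dot y^+-1|\leq2\nu/K\leq\nu,\qquad|z^+|+|\dot z^+|\leq\delta/2+\nu\delta\leq\delta .
$$
This proves \eqref{EqWindow}, and \eqref{EqPast} in this range.

Where $y\leq2K$, we have $y^+\leq\min(y_0,0)-K$, by (i). Property (ii) gives
$$
\tfrac14e^{\min(y_0,0)/2}\leq\dot y\leq K+2 .
$$
Since $2K\leq e^{K/2}$, it follows that $\frac12e^{y^+/2}\leq\dot y^+\leq2$. If $y_0\geq0$, then (iv) gives $|z^+|+|\dot z^+|\leq C_1\delta$. If $y_0\leq0$, then (i) gives
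\[
|z^+|+|\dot z^+|\leq C_1\delta(2-e^{y_0})+\iota\delta e^{y_0}\leq C_1\delta(2-e^{y^+}).\qedhere
\]
\end{proof}

\section{Stirred geodesics in the configuration space}\label{SectionGeometry}

\subsection{Stirring and time dependent metrics}

Let $(\Phi_t)$ be a continuous path of volume preserving diffeomorphisms of $M$, with $\Phi_0=\Id$. A fluid \textbf{stirred by $\Phi$} has a flow of the form $\varphi_t=\Phi_t\circ\psi_t$, where $\psi$ is the flow of a divergence-free vector field $w$. Its own velocity is $u_t:=\Phi_{t*}w_t$, and its law of motion is Kelvin's theorem:
\begin{equation}\label{EqKelvin}
u_t^\flat-\varphi_{t*}u_0^\flat\quad\text{is exact.}
\end{equation}
For $\Phi\equiv\Id$ this is Euler's equation.

By a \textbf{smooth noise} we mean a process $W=\sum_j\sigma_jW^j$, with divergence-free vector fields $\sigma_j$ such that $\sum_j\|\sigma_j\|_{C^l}^2<\infty$ for all $l$. Its Stratonovich flow $\Phi$ is a continuous path of smooth volume preserving diffeomorphisms \cite{Kunita}. In that case $d\varphi_t=u_t(\varphi_t)\,dt+\sum_j\sigma_j(\varphi_t)\circ dW^j_t$. By the Kunita--It\^o--Wentzell formula, \eqref{EqKelvin} is then the integrated form of Holm's equation
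\begin{equation}\label{EqHolm}
du^\flat+\mathcal L_uu^\flat\,dt+\sum_j\mathcal L_{\sigma_j}u^\flat\circ dW^j=0\qquad\text{modulo exact forms};
\end{equation}
see \cite{Holm,CFH,BHLT}. Its exterior derivative is \eqref{EqSALT}. We work with the form \eqref{EqKelvin}, which makes sense path by path.

All metrics below have volume form $\Vol$. Given such a metric $\sg$ and a one-form $\gamma$, let $P_\sg\gamma$ be the unique divergence-free vector field $w$ such that $\sg(w,\cdot)-\gamma$ is exact. Pulling \eqref{EqKelvin} back by $\Phi_t$ gives
\begin{equation}\label{EqEuler}
\dot\psi_t=w_t\circ\psi_t,\qquad\psi_0=\Id,\qquad w_t=P_{g_t}(\psi_{t*}\gamma_0),
\end{equation}
with $g_t=\Phi_t^*g$ and $\gamma_0=u_0^\flat$. No time derivative of $g_t$ appears here, and $\gamma_0$ matters only modulo exact forms. A \emph{solution} of \eqref{EqEuler} is a path $w$ that is continuous in $C^1$ and locally bounded in $C^{1,\alpha}$. The following facts are proved in Appendix \ref{AppendixLocal}.

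\begin{proposition}\label{PropLocal}
Let $(g_t)_{t\geq0}$ be a continuous path of $C^2$ metrics, and $0<\alpha<1$. Let $\gamma_0$ be continuous, with $\dd\gamma_0\in C^\alpha$.
\begin{enumerate}
\item[(a)] Equation \eqref{EqEuler} has a unique maximal solution, which depends on the path of metrics in a non-anticipating way. If its lifetime $T_*$ is finite, then $\int_0^{T_*}\|w_t\|_{C^1}dt=\infty$. The solution is smooth in space if $\gamma_0$ is smooth and $(g_t)$ is continuous in $C^\infty$.
\item[(b)] Let $T<T_*$. Assume that $g^N_t\to g_t$ in $C^2$, uniformly on $[0,T]$, and that $\gamma_0^N\to\gamma_0$ uniformly, with $\dd\gamma_0^N$ bounded in $C^\alpha$. Then the corresponding solutions exist on $[0,T]$ for large $N$, and converge to $w$ in $C([0,T],C^1)$.
\end{enumerate}
\end{proposition}

\subsection{Biot--Savart operators}

Fix a point $o\in M$. Choose coordinates centred at $o$ in which $\Vol$ is Lebesgue measure and $g(0)$ is the identity. Fix a small coordinate ball $O$ around $o$, and an integer $m>\frac d2+1$. Let $\mathcal K_0$ be the kernel of the Euclidean Biot--Savart law, which recovers a divergence-free field from its vorticity two-form.

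\begin{lemma}\label{LemmaBS}
For each smooth metric $\sg$ there is an operator $\mathcal B_\sg$ such that $P_\sg\gamma=\mathcal B_\sg\,\dd\gamma$ whenever $\gamma$ has compact support in $O$. Denote its kernel by $\mathcal K_\sg$. The following holds on $O$, uniformly for $\sg$ in a $C^\infty$ neighbourhood of $g$.
\begin{enumerate}
\item[(a)] One has $|\partial_x^l\mathcal K_\sg(x,x')|\lesssim|x-x'|^{1-d-l}$, for $0\leq l\leq m+1$.
\item[(b)] The operator $\mathcal B_\sg$ and its iterated commutators with at most $m$ coordinate derivatives are bounded from $L^2$ to $H^1$. Their kernels are $O(|x-x'|^{1-d})$.
\item[(c)] Let $\eta_1>0$. If $\sg$ is close enough to $g$ in $C^\infty$, and $x,x'$ are close enough to $0$, then
$$
|\partial_x\mathcal K_\sg(x,x')-\nabla\mathcal K_0(x-x')|\leq\eta_1|x-x'|^{-d}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the Green operator of the Hodge Laplacian of $g$, and let $(h_j)$ be an orthonormal basis of harmonic one-forms. Modulo exact forms, $\gamma=\dd^*\mathcal G\,\dd\gamma+\sum_j(\gamma,h_j)h_j$. By the Poincar\'e lemma, $h_j=\dd^*a_j$ on $O$ for some smooth two-form $a_j$, so $(\gamma,h_j)=(\dd\gamma,a_j)$. Thus $\gamma=\mathcal T\dd\gamma$ modulo exact forms, for a fixed classical pseudodifferential operator $\mathcal T$ of order $-1$.

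Set $\mathcal B_\sg:=P_\sg\mathcal T$. We have $P_\sg\gamma=\sg^{-1}\big(\gamma-\dd\Delta_\sg^{-1}\operatorname{div}\sg^{-1}\gamma\big)$, where $\Delta_\sg$ is inverted on the fixed space of functions with zero mean. So $\mathcal B_\sg$ is a pseudodifferential operator of order $-1$ that depends continuously on $\sg\in C^\infty$. Its commutators with vector fields also have order $-1$. Statements (a) and (b) are the standard kernel and Sobolev bounds for operators of that order \cite[Chapter 7]{Taylor}.

The constant in (a) for $\mathcal B_\sg-\mathcal B_g$ tends to zero as $\sg\to g$. The principal symbol of $\mathcal B_g$ at $x=0$ is the Euclidean one. So for $\sg=g$ the difference in (c) is $O\big((|x|+|x'|)\,|x-x'|^{-d}\big)$. This proves (c).
\end{proof}

\section{Explosion on the diffeomorphism group}\label{SectionExplosion}

\subsection{Stable explosion}

\begin{theorem}\label{ThmMain}
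There exist $\alpha\in(0,1)$, an integer $k\geq2$, a number $\eta>0$, and a divergence-free vector field $u_0\in C^{1,\alpha}(M)\cap C^\infty(M\setminus\{o\})$ with the following property. Let $(g_t)$ be any continuous path of $C^k$ metrics with volume form $\Vol$, such that
$$
\sup_{0\leq t\leq1}\|g_t-g\|_{C^k}<\eta .
$$
Then the solution of \eqref{EqEuler} with $\gamma_0=u_0^\flat$ has lifetime $T_*\leq1$, and $\int_0^{T_*}\|w_t\|_{C^1}dt=\infty$. If $d\geq5$, one can take $u_0\in H^{\frac d2+1+\alpha}$.
\end{theorem}

If $w$ solves \eqref{EqEuler}, then $\lambda w_{\lambda t}$ solves it with data $\lambda\gamma_0$ and metrics $g_{\lambda t}$. It is thus enough to prove the theorem with the time $1$ replaced by $12$.

\begin{proof}
\emph{Step 1: the initial velocity.} Fix the profiles and constants of Proposition \ref{PropRenorm}. We shall choose a large $\Lambda$, then a small $\eps\leq\eps_0$ with $1/\eps$ an integer, and finally a small $\ell_0$ and the neighbourhood of $g$. In Steps 2 to 5, constants do not depend on these parameters, nor on the number of needles.

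The needles are numbered $i=1,2,\dots$. The first $1/\eps$ carry the profile of the starting programme. They are followed by \emph{generations} $n=0,1,2,\dots$. Each generation consists of $\bar\rho/\eps$ needles, carrying in order the profiles of a chain for the main programme. Let $\phi_i$ be the profile of needle $i$ and $n_i$ its generation, with $n_i=0$ for the starting needles. Set
$$
\ell_i:=\ell_0\Lambda^{-i},\qquad B_i(0):=e^{-n_iYA},\qquad\gamma_i:=\eps K^{n_i}\ell_i^2\,\big(\ell_iB_i(0)\big)_*(\phi_i\,\dd\xi_d),
$$
and
$$
\gamma_0:=\sum_{i\geq1}\gamma_i,\qquad u_0:=P_g\gamma_0 .
$$
For large $\Lambda$ the supports shrink to $o$, and the series converges uniformly.

Let needle $i$ belong to generation $n$. The form $\dd\gamma_i$ has size $O(K^ne^{-(d-2)nY})$ and is supported in a set of volume $O(\ell_i^d)$. Each derivative costs at most a factor $r_i^{-1}$, where $r_i=\ell_ie^{-nY}$. By interpolation,
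$$
\|\dd\gamma_i\|_{C^\alpha}\lesssim\big(Ke^{-(d-2)Y}\big)^nr_i^{-\alpha},\qquad\|\dd\gamma_i\|_{H^{d/2+\alpha}}\lesssim\big(Ke^{(2-d/2)Y}\big)^nr_i^{-\alpha}.
$$
Once all parameters are fixed, $r_i^{-1}$ grows at most exponentially in $n$. Recall that $Y=3K$. For small $\alpha$, the first bound is therefore summable, and so is the second if $d\geq5$. Elliptic regularity gives the stated regularity of $u_0$.

\smallskip

\emph{Step 2: truncation and bootstrap.} We shall impose on the metrics finitely many conditions from Lemma \ref{LemmaBS}. They hold for all smooth metrics in some open $C^k$ ball around $g$, and this defines $k$ and $\eta$. Suppose that $(g_t)_{t\leq12}$ stays in this ball and that $T_*>12$.

Approximate $(g_t)$ by continuous paths of smooth metrics in the same ball, by mollifying in space and restoring the volume form with a conformal factor. Truncate $\gamma_0$ after generation $N-1$, which leaves $I$ needles. By Proposition \ref{PropLocal}, for large $N$ the corresponding smooth solutions exist on $[0,12]$ and are bounded in $C^1$, uniformly in $N$. We shall contradict this bound. From now on $w,\psi,g_t$ refer to the $N$th approximation.

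Set
$$
\omega_i:=\psi_{t*}\dd\gamma_i,\qquad w_i:=P_{g_t}\psi_{t*}\gamma_i,\qquad c(t):=\psi_t(o),
$$
so that $w=\sum_{i\leq I}w_i$. For $i\leq I+1$, define $B_i(t)\in SL_d(\R)$ by
\begin{equation}\label{EqBi}
\dot B_i=M_iB_i,\qquad M_i:=\sum_{j<i}\nabla w_j(c).
\end{equation}
Let $y_i,z_i$ be its stretch and tilt. For $0\leq n\leq N$, let $(y^{(n)},z^{(n)})$ be this pair for the first needle of generation $n$. We describe needle $i\leq I$ in the coordinates $x=c+\ell_iB_i\xi$, by setting
$$
\Omega_i(t,\xi):=\frac1{\eps K^{n_i}}\,B_i^T\,\omega_i(t,c+\ell_iB_i\xi)\,B_i .
$$
Then $\Omega_i(0)=\dd\phi_i\wedge\dd\xi_d$. Split $\Omega_i=\Omega_i'+\Omega_i''$, where $\Omega_i'$ collects the entries that have one index equal to $d$. Set
$$
\mathcal N_i:=\|\Omega_i'-\Omega_i(0)\|_{H^m}+e^{-dy_i}\|\Omega_i''\|_{H^m}.
$$
Let $U$ be the closed ball of radius $1/2$ centred at $e_d$, and $U_i:=c+\ell_iB_iU$. Let $T\leq12$ be the largest time up to which the following conditions hold, for all $n\leq N$ and $i\leq I$:
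\begin{enumerate}
\item[(H1)] $y^{(n)}\leq10$;
\item[(H2)] $y_i\leq y_*$ and $|z_i|\leq1$;
\item[(H3)] $\mathcal N_i\leq\sqrt\eps$, the form $\psi_{t*}\gamma_i$ is supported in $U_i$, and $U_i\cup\{c\}\subset\{|x|\leq\sqrt{\ell_0}\}$.
\end{enumerate}
They hold strictly at time zero. We show that all of them hold strictly on $[0,T]$, except possibly $y^{(N)}\leq10$.

The width, length and strength of needle $i$ are
$$
r_i:=\ell_ie^{y_i},\qquad L_i:=\ell_ie^{(1-d)y_i},\qquad b_i:=K^{n_i}e^{(d-2)y_i}.
$$
By (H2), we have $r_i\lesssim L_i$ and $|(\ell_iB_i)^{-1}|\lesssim r_i^{-1}$. The set $U_i$ lies in a cylinder of radius $O(r_i)$, it has volume $O(r_i^{d-1}L_i)$, and its points satisfy $|x-c|\asymp L_i$. For any antisymmetric matrix $X$,
\begin{equation}\label{EqConj}
\begin{gathered}
|B_i^{-T}XB_i^{-1}|\lesssim e^{(d-2)y_i}\big(|X'|+e^{-dy_i}|X''|\big),\\
|(B_i^TXB_i)'|\lesssim e^{(2-d)y_i}|X|,\qquad|(B_i^TXB_i)''|\lesssim e^{2y_i}|X| .
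\end{gathered}
\end{equation}
In particular, by (H3), the function $\xi\mapsto\omega_i(c+\ell_iB_i\xi)$ has $H^m$ norm $O(\eps b_i)$.

\smallskip

\emph{Step 3: the matrices form chains.} We have $\nabla w_i(c)=\int\partial_x\mathcal K_{g_t}(c,x')\,\omega_i(x')\,dx'$. If we replace the kernel by the Euclidean one and $\Omega_i$ by $\Omega_i(0)$, this integral becomes $\eps K^{n_i}F_{\phi_i}(B_i)$. Since $\int_{U_i}|x'-c|^{-d}dx'\lesssim e^{d(d-1)y_i}$, Lemma \ref{LemmaBS}(c), (H3) and \eqref{EqConj} give
$$
\nabla w_i(c)=\eps K^{n_i}\big(F_{\phi_i}(B_i)+E_i\big),\qquad|E_i|\lesssim(\eta_1+\sqrt\eps)\,e^{(d^2-2)y_i}.
$$
As $d^2-2\geq d+1$, we get $|E_i|\leq\eta_0e^{(d+1)y_i}$ once $\eta_1$ and $\eps$ are small. This determines the neighbourhood of $g$ and an upper bound on $\ell_0$.

By \eqref{EqBi}, the starting needles form an $(\eps,\eta_0)$-chain whose first matrix is the identity and whose output is $(y^{(0)},z^{(0)})$. In the time $\tau=K^nt$, generation $n$ forms an $(\eps,\eta_0)$-chain with input $(y^{(n)},z^{(n)})$. The last matrix of that chain is the first matrix of generation $n+1$, multiplied on the right by $e^{YA}$. So its renormalized output is $(y^{(n+1)},z^{(n+1)})$, in the time $K^{n+1}t$.

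Proposition \ref{PropRenorm} and (H1) show, by induction on $n\leq N$, that $(y^{(n)},z^{(n)})$ is admissible in the time $K^nt$. They also show that $T<11$, that $y^{(n)}<10$ for $n<N$, and that (H2) holds strictly. Finally, \eqref{EqInput} and \eqref{EqCrude} give
\begin{equation}\label{EqThree}
|y_{i+1}-y_i|\lesssim1,\qquad y_i(s)\leq y_i(t)+C\quad(s\leq t),\qquad\int_0^Tb_i\,dt\lesssim1 .
\end{equation}

\smallskip

\emph{Step 4: the needles keep their shape.} Fix $i$. With $x=c+\ell_iB_i\xi$, set
$$
v(\xi):=(\ell_iB_i)^{-1}\big(w(x)-w(c)-M_i(x-c)\big),\qquad\mathsf e(\xi):=\nabla w(x)-M_i .
$$
The field $v$ is the velocity of the particles in the coordinate $\xi$, and $\nabla v=B_i^{-1}\mathsf eB_i$. We claim that, for large $\Lambda$,
\begin{equation}\label{EqClaim}
\|v\|_{H^m(U)}+\|\mathsf e\|_{H^m(U)}\lesssim\eps\,\tilde b_i,\qquad\tilde b_i:=\sum_j2^{-|i-j|}b_j .
\end{equation}
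We estimate the contribution of each $w_j$. A derivative in $\xi$ is a derivative in $x$ along a constant vector of length $O(L_i)$. By \eqref{EqThree}, the ratios $r_{j+1}/r_j$ and $L_{j+1}/L_j$ are comparable to $1/\Lambda$. Since $L_1=\ell_1$, all the $L_j$ are at most $\ell_0$ for large $\Lambda$. At a distance $D\gtrsim L_j$ from $U_j$, Lemma \ref{LemmaBS}(a) gives
\begin{equation}\label{EqFar}
|\nabla^lw_j|\lesssim\eps b_j\,r_j^{d-1}L_j\,D^{1-d-l}\lesssim\eps b_j\,r_j\,D^{-l},\qquad0\leq l\leq m+1 .
\end{equation}
In particular $|w_j(c)|\lesssim\eps b_jr_j$.

\emph{Larger needles.} If $j<i$, the convex hull of $U_i\cup\{c\}$ is at distance $\gtrsim L_j$ from $U_j$. The affine part of $w_j$ at $c$ has been subtracted in $v$ and $\mathsf e$. By Taylor's formula and \eqref{EqFar}, the contribution of $w_j$ to their $C^m(U)$ norms is at most a constant times
$$
\eps b_j\Big(\frac{r_j}{r_i}\,\frac{L_i^2}{L_j^2}+\frac{L_i}{L_j}\Big)\lesssim\eps b_j\,(C/\Lambda)^{i-j}.
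$$

\emph{Smaller needles.} If $j>i$, the set $U_i$ is at distance $\gtrsim L_i$ from $U_j$. By \eqref{EqFar}, the contribution of $w_j$ is at most a constant times $\eps b_jr_j/r_i\leq\eps b_j(C/\Lambda)^{j-i}$.

\emph{Self-interaction.} Commute up to $m$ derivatives in $\xi$ through $\mathcal B_{g_t}$. Since $L_i\leq1$, we obtain a sum of terms $\mathcal B'\partial_\xi^\beta\omega_i$, with $|\beta|\leq m$ and with operators $\mathcal B'$ that obey the bounds of Lemma \ref{LemmaBS}(b). The bound from $L^2$ to $H^1$ shows that $\nabla w_i$, as a function of $\xi$, has $H^m(U)$ norm $O(\eps b_i)$. Since $d\geq3$ and $U_i$ lies in a cylinder of radius $O(r_i)$,
$$
\sup_x\int_{U_i}|x-x'|^{1-d}\,dx'\lesssim r_i .
$$
By Schur's test, $w_i$ has $H^m(U)$ norm $O(\eps b_ir_i)$ as a function of $\xi$. Its contribution to $v$ is thus $O(\eps b_i)$. This proves \eqref{EqClaim}.

\smallskip

The form $\omega_i$ is transported by $w$. With $X:=B_i^{-T}\Omega_iB_i^{-1}$, this reads
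$$
\partial_t\Omega_i+v\cdot\nabla\Omega_i=-B_i^T\big(\mathsf e^TX+X\mathsf e\big)B_i=:\mathcal R .
$$
The space $H^m(U)$ is an algebra. So \eqref{EqConj}, (H3) and \eqref{EqClaim} give
$$
\|\mathcal R'\|_{H^m}\lesssim\eps\tilde b_i,\qquad\|\mathcal R''\|_{H^m}\lesssim\eps\tilde b_i\,e^{dy_i}.
$$
As $m>\frac d2+1$, a solution of $\partial_tf+v\cdot\nabla f=\mathcal S$ supported in $U$ satisfies the usual energy estimate
$$
\frac d{dt}\|f\|_{H^m}\lesssim\|v\|_{H^m(U)}\|f\|_{H^m}+\|\mathcal S\|_{H^m}.
$$
Apply it to $\Omega_i''$, and to $\Omega_i'-\Omega_i(0)$, whose equation has the additional source $-v\cdot\nabla\Omega_i(0)$. Both functions vanish at time zero. By \eqref{EqThree}, we have $\int_0^T\tilde b_i\,dt\lesssim1$, and $e^{dy_i(s)}\lesssim e^{dy_i(t)}$ for $s\leq t$. We conclude that
$$
\mathcal N_i\lesssim\eps\qquad\text{on }[0,T].
$$
By \eqref{EqClaim}, the particles of needle $i$ move by $O(\eps)$ in the coordinate $\xi$. Also $|c|\lesssim\eps\sum_j\int_0^Tb_jr_j\,dt\lesssim\ell_0$. Hence (H3) holds strictly if $\eps$ and $\ell_0$ are small.

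\smallskip

\emph{Step 5: conclusion.} Since $T<11$, and all the other conditions hold strictly, we must have $y^{(N)}(T)=10$. Admissibility gives $\partial_ty^{(N)}(T)\geq K^N/2$. The derivative of the stretch of a path $B=Re^ze^{yA}$ is a linear function of $\dot BB^{-1}$, with coefficients depending only on $R$ and $z$. These coefficients are bounded for $|z|\leq1$. As $M_{I+1}=\nabla w(c)$, we obtain
$$
|\nabla w(T,c(T))|\gtrsim K^N .
$$
For large $N$ this contradicts the uniform $C^1$ bound of Step 2. So $T_*\leq12$, and the divergence of the integral follows from Proposition \ref{PropLocal}(a).
\end{proof}

Take for $g_t$ the constant path $\Psi^*g$, with $\Psi$ volume preserving and close to the identity in $C^{k+1}$. We see that the deterministic Euler flow on $(M,g)$ explodes for all the initial velocities $P_g(\Psi_*u_0^\flat)$.

\subsection{Random stirring}

\begin{theorem}\label{ThmNoise}
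Let $u_0$ be the vector field of Theorem \ref{ThmMain}, and let $W$ be any smooth noise. Denote by $T_*(\lambda)$ the lifetime of the $C^{1,\alpha}$ solution of Holm's equation \eqref{EqHolm} started from $\lambda u_0$. Then
$$
\mathbb P\big(T_*(\lambda)\leq1/\lambda\big)>0\quad\text{for every }\lambda>0,\qquad\lim_{\lambda\to\infty}\mathbb P\big(T_*(\lambda)\leq1/\lambda\big)=1 .
$$
On the event of explosion, $\int_0^{T_*(\lambda)}\|u_t\|_{C^1}\,dt=\infty$.
\end{theorem}

\begin{proof}
Let $\mathcal U$ be the open set of smooth volume preserving diffeomorphisms $\Psi$ such that $\|\Psi^*g-g\|_{C^k}<\eta$. By scaling and Theorem \ref{ThmMain}, we have $T_*(\lambda)\leq1/\lambda$ as soon as $\Phi_t\in\mathcal U$ for all $t\leq1/\lambda$. The probability of this event tends to $1$ as $\lambda\to\infty$, by continuity of $\Phi$. On bounded time intervals the $C^1$ norms of $u$ and $w$ are comparable, which gives the last assertion.

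It remains to see that $\Phi$ stays in $\mathcal U$ for an arbitrarily long time with positive probability. This holds on some interval $[0,\tau]$. So the support of the law of $(\Phi_t)_{t\leq\tau}$ contains a path $(\Psi_t)$ with values in $\mathcal U$. The process $(\Phi_{\tau-t}\circ\Phi_\tau^{-1})_{t\leq\tau}$ is the Stratonovich flow of the noise $W_{\tau-t}-W_\tau$ \cite{Kunita}, which has the same law as $W$. Hence $(\Psi_{\tau-t}\circ\Psi_\tau^{-1})$ is in the support as well.

The increments of $\Phi$ over successive intervals of length $\tau$ are independent and identically distributed, and concatenation is continuous. So the path that runs back and forth along $\Psi$ is in the support of the law of $\Phi$, on any bounded time interval. This path stays in the open set $\mathcal U$.
\end{proof}

The limit $\lambda\to\infty$ used only the continuity of $\Phi$ at time zero in $C^{k+1}$. It therefore holds for any random stirring with continuous paths in that topology. This includes stirring by the kinetic Brownian motion of \cite{ABP}, or by its Brownian limit, stopped before their lifetimes, when $s>\frac d2+k+1$.

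\subsection{Cartan development}\label{SubsectionCartan}

Recall that the Cartan development of a path $(X_t)$ in the tangent space at the identity solves $\dot\varphi_t=e_t(\dot X_t)$, where the frame $e_t$ is parallel transport along $\varphi$. For a Brownian path the equation is read in the Stratonovich sense.

\begin{corollary}
Let $d\geq5$ and $s=\frac d2+1+\alpha$. The group $\mathscr M_0$ of volume preserving $H^s$ diffeomorphisms of $M$ is geodesically incomplete for the $L^2$ metric. There is a Brownian motion in $T_\Id\mathscr M_0$, with covariance of rank one, whose Cartan development explodes almost surely.
\end{corollary}

\begin{proof}
Since $H^s\subset C^{1,\alpha}$, the geodesic with initial velocity $u_0$ does not exist beyond time $1$. If $\beta$ is a real Brownian motion, the development of $\beta_tu_0$ is this geodesic evaluated at time $\beta_t$.
\end{proof}

The situation is opposite for strong metrics, such as those of \cite{BV}. The following statement confirms the global existence expected in \cite{ABP}. Its proof adapts the homogeneity argument known for geodesics \cite{GBR,BV}.

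\begin{proposition}
Let $\mathscr G$ be the group of $H^s$ diffeomorphisms of $M$, or its volume preserving subgroup, with $s>\frac d2+1$. Endow it with a smooth right invariant metric that induces the $H^s$ topology on the tangent spaces. Then the Cartan development of any $C^1$ path exists for all times; in particular, so does kinetic Brownian motion. Almost surely, the same holds for any Brownian motion with trace class covariance.
\end{proposition}

\begin{proof}
Choose a ball centred at the identity in a chart. Take it so small that the metric is uniformly equivalent to the norm of the model space $E$, and that the Christoffel map $\mathsf C$ and its first two derivatives are bounded.

Write the Brownian motion as $\sum_jY_jW^j$, with $\sum_j|Y_j|^2=R^2<\infty$. The position $x$ and the vectors $f_j=e_t(Y_j)$ solve
$$
dx=\sum_jf_j\circ dW^j,\qquad df_l=-\sum_j\mathsf C(x)(f_j,f_l)\circ dW^j .
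$$
This is an equation in $E\times\ell^2(E)$. Its It\^o coefficients are bounded and Lipschitz as long as $x$ is in the ball and $(f_j)$ is bounded. Parallel transport preserves $\sum_j|f_j|^2=R^2$. So the solution exists until $x$ leaves the ball of half the radius. This exit time exceeds some $t_R>0$ with probability at least $1/2$, whatever the initial isometric frame.

At the exit time, bring the process back to the identity by a right translation, which is a smooth isometry, and start again. By the conditional Borel--Cantelli lemma, the sum of the successive durations is almost surely infinite. The transport of any other vector solves a linear equation along the path. For a $C^1$ path, the same argument gives a deterministic lower bound on the durations, on each compact time interval.
\end{proof}

\medskip

Two questions remain open. The first is whether Theorem \ref{ThmNoise} holds for a smooth initial velocity; our cascade only gives a small H\"older exponent. The second is whether the kinetic Brownian motion of \cite{ABP}, for the $L^2$ metric and a non-degenerate noise, explodes with positive probability. That process does not obey Kelvin's theorem, and neither does Euler's equation with an additive noise. Such perturbations create vorticity at the centre of the cascade, where it would be stretched as fast as the needles are. A further stabilizing mechanism would be needed to treat them.

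\appendix

\section{Local theory for time dependent metrics}\label{AppendixLocal}

We prove Proposition \ref{PropLocal}. Set $[\gamma]:=\|\gamma\|_\infty+\|\dd\gamma\|_{C^\alpha}$. Constants are uniform for metrics in a compact subset of $C^2$. By Hodge theory for $g$, a form $\gamma$ agrees modulo exact forms with a form of $C^{1,\alpha}$ norm $O([\gamma])$. Schauder estimates for $\Delta_\sg$ then give
\begin{equation}\label{EqSchauder}
\|P_\sg\gamma\|_{C^{1,\alpha}}\lesssim[\gamma].
\end{equation}
As an operator on $L^2$, $P_\sg$ is bounded, it vanishes on exact forms, and it is a Lipschitz function of $\sg\in C^0$.

Let $w$ be a divergence-free field with flow $\psi$, and set $\gamma_t=\psi_{t*}\gamma_0$. Integration along characteristics gives
\begin{equation}\label{EqTransport}
[\gamma_t]\lesssim[\gamma_0]\,\exp\Big(C\int_0^t\|w\|_{C^1}\Big)\Big(1+\int_0^t\|w\|_{C^{1,\alpha}}\Big).
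\end{equation}
Let $\tilde w,\tilde\gamma_t$ be a second such pair. The formulas of Duhamel and Cartan show that, modulo exact forms,
$$
\gamma_t-\tilde\gamma_t=\psi_{t*}(\gamma_0-\tilde\gamma_0)-\int_0^t(\psi_t\circ\psi_s^{-1})_*\big(\dd\tilde\gamma_s(w_s-\tilde w_s,\cdot)\big)\,ds .
$$
This identity is proved first for smooth data, and then by approximation. Hence
\begin{equation}\label{EqDifference}
\|P_{g_t}\gamma_t-P_{\tilde g_t}\tilde\gamma_t\|_{L^2}\leq C\Big(\|\gamma_0-\tilde\gamma_0\|_{L^2}+\|g_t-\tilde g_t\|_{C^0}+\int_0^t\|w-\tilde w\|_{L^2}\Big),
\end{equation}
where $C$ depends on $[\tilde\gamma_0]$ and on $\int_0^t(\|w\|_{C^1}+\|\tilde w\|_{C^1})$.

Consider the paths of divergence-free fields in $C([0,T],L^2)$ that are bounded by $R$ in $C^{1,\alpha}$. They form a complete metric space, and they are continuous in $C^1$ by interpolation. Take $R$ large, and then $T$ small, in terms of $[\gamma_0]$. By \eqref{EqSchauder}--\eqref{EqDifference}, the map $w\mapsto(P_{g_t}\gamma_t)_t$ is a contraction of this space. This gives a local solution, and the Picard iterates are non-anticipating. Uniqueness follows from \eqref{EqDifference}.

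As long as $\int\|w\|_{C^1}$ is finite, \eqref{EqSchauder}, \eqref{EqTransport} and Gr\"onwall's lemma bound $[\gamma_t]$, so the solution can be continued. For smooth data, the higher order versions of \eqref{EqSchauder} and \eqref{EqTransport} are linear in the highest norm, and smoothness propagates by induction. This proves (a).

For (b), work on the largest subinterval of $[0,T]$ on which $\|w^N\|_{C^1}\leq1+\sup_{[0,T]}\|w\|_{C^1}$. There $w^N$ is bounded in $C^{1,\alpha}$, uniformly in $N$. By \eqref{EqDifference} and Gr\"onwall's lemma, $w^N-w$ tends to zero in $L^2$, hence in $C^1$ by interpolation. The same argument applies at time zero. So for large $N$ this subinterval is the whole of $[0,T]$. \qed

\end{document}
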